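\documentclass[oneside,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Approximation on manifolds over local fields]{On approximation of points on manifolds over local fields by rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

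\section{\bf Introduction}

Throughout $k$ is a global field, $S$ is a finite non-empty set of places of $k$, $n\ge2$ and $N=n+1$. For a place $v$, $k_v$ is the completion of $k$ and $|a|_v$ is the factor by which multiplication by $a\in k_v$ changes Haar measure. Thus $|a|_v$ is the square of the usual modulus if $k_v=\CC$, the product formula holds, and $|a+b|_v\le4\max(|a|_v,|b|_v)$. For a vector $y$, $|y|_v$ is the largest absolute value of a coordinate. The main case to keep in mind is $k=\QQ$, $S=\{p\}$.

The height of a non-zero vector $y$ over $k$ is $H(y)=\prod_v|y|_v$, and the height of a point $r\in k^n$ is $H(r)=H(1,r_1,\dots,r_n)$. For every $v\in S$ we are given an open set $U_v\subset k_v^{d_v}$, where $1\le d_v\le n$, and a manifold in $k_v^n$ parametrised by
$$
f_v=(f_{v,1},\dots,f_{v,n}):U_v\to k_v^n,\qquad f_{v,i}(x)=x_i\quad(1\le i\le d_v).
$$
We put $U=\prod_{v\in S}U_v$ and write $\mu$ for Haar measure. The functions $\psi_v:[1,\infty)\to(0,1]$, $v\in S$, are non-increasing, and $\Psi=\prod_{v\in S}\psi_v$. The symbols $\ll$ and $\asymp$ have their usual meaning. A function $F$ is {\em $(C,\alpha)$-good}\/ on a set if for every ball $B$ in that set and every $\ve>0$
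$$
\mu\{x\in B:|F(x)|<\ve\sup\nolimits_B|F|\}\le C\ve^\alpha\mu(B).
$$

\begin{definition}\label{def}
The map $f_v$ is {\em admissible}\/ at a point if, on some ball about this point, it is of class $C^2$, the functions $1,f_{v,1},\dots,f_{v,n}$ are linearly independent over $k_v$, and all their linear combinations are $(C,\alpha)$-good with the same $C,\alpha>0$.
\end{definition}

Here $C^2$ means holomorphic if $k_v=\CC$, and refers to continuity of the difference quotients if $k_v$ is ultrametric \cite[\S3]{KT}. Every non-degenerate map is admissible. Recall that a $C^l$ map, $l\ge2$, is non-degenerate at a point if its partial derivatives of orders $1,\dots,l$ at that point span $k_v^n$. For the admissibility see \cite[Proposition~3.4]{KM} in the real case and \cite[\S4]{KT} in the ultrametric case. The complex case follows from the real one on taking real and imaginary parts. Polynomial maps with $1,f_{v,1},\dots,f_{v,n}$ linearly independent are admissible in every characteristic \cite[Lemma~2.4]{KT}.

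In 1998 D.~Kleinbock and G.~Margulis \cite{KM} proved that non-degenerate submanifolds of $\RR^n$ are extremal. The Khintchine--Groshev theorem for linear forms on such manifolds was obtained in \cite{Ber02,BKM,BBKM}. Approximation by rational points took much longer. Planar curves were treated in \cite{BDV,VV}. In 2012 V.~Beresnevich \cite{Ber12} proved the divergence part of Khintchine's theorem for analytic manifolds, in 2023 V.~Beresnevich and L.~Yang \cite{BY} proved the convergence part, and V.~Beresnevich and S.~Datta \cite{BD} then removed the analyticity. Inhomogeneous and weighted versions over $\RR$ can be found in \cite{BD,BDY}.

For products of real and $p$-adic manifolds extremality is due to D.~Kleinbock and G.~Tomanov \cite{KT}. Criteria of Khintchine type are known there for linear forms: see \cite{BBK} for the curve $(x,\dots,x^n)$ in $\QQ_p^n$, and \cite{MS1,MS2,DG} for analytic manifolds. For approximation by rational points on $p$-adic manifolds, V.~Beresnevich, J.~Levesley and B.~Ward \cite{BLW} pointed out that no such criterion was available. They obtained a lower bound for the Hausdorff dimension and posed the problem of the matching upper bound, which was open even for planar curves \cite[Remark~2.15]{BLW}. Over $\mathbb F_q((T^{-1}))$ linear forms on analytic manifolds are treated in \cite{DaG}. The result closest to ours is that of N.~Soffer Aranov, S.~Das, A.~Ganguly and A.~Pandey \cite{SDGP}, who proved the convergence part of Khintchine's theorem for analytic manifolds over this field.

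We prove both parts for all admissible manifolds, over any global field and at any finite set of places.

\begin{theorem}\label{t1}
Let each $f_v$ be admissible almost everywhere, and let $\cS(\psi)$ be the set of $x=(x_v)\in U$ such that the system
\begin{equation}\label{e:sim}
|f_v(x_v)-r|_v<\psi_v(H(r))\qquad(v\in S)
\end{equation}
has infinitely many solutions $r\in k^n$. Then $\cS(\psi)$ is null if the sum $\sum_{h=1}^\infty h^n\Psi(h)^n$ converges, and has full measure in $U$ if it diverges.
\end{theorem}

Besides $p$-adic manifolds, this covers complex manifolds approximated by points over $\QQ(i)$, real manifolds approximated by points over a real number field, and approximation by the same point in several metrics. The proof also gives the dual statement. For $z=(z_0,\dots,z_n)$ put $F_{z,v}=z_0+z_1f_{v,1}+\dots+z_nf_{v,n}$.

\begin{theorem}\label{t2}
Let each $f_v$ be admissible almost everywhere, and let $\cL(\psi)$ be the set of $x\in U$ such that the system
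\begin{equation}\label{e:dual}
|F_{z,v}(x_v)|_v<\psi_v(H(z))\,|z|_v\qquad(v\in S)
\end{equation}
has infinitely many solutions $z\in\PP^n(k)$. Then $\cL(\psi)$ is null if the sum $\sum_{h=1}^\infty h^n\Psi(h)$ converges, and has full measure in $U$ if it diverges.
\end{theorem}

In \cite{MS2,DG} the divergence part is obtained for one place only, and its extension to several places is proposed in \cite[\S9]{MS2}.

In the next two theorems $S=\{v\}$ and we omit the index $v$. The Hausdorff measure $\cH^s$ is defined with diameters measured by $|\cdot|_v$.

\begin{theorem}\label{t3}
Let $f$ be admissible at $x^0$ and let $m=n-d$. Then there are a ball $B_0$ about $x^0$ and a number $s_0<d$ such that, for $s_0<s<d$, the measure $\cH^s(\cS(\psi)\cap B_0)$ is zero if the sum
\begin{equation}\label{e:jar}
\sum_{h=1}^\infty h^n\psi(h)^{s+m}
\end{equation}
converges, and is infinite if it diverges.
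\end{theorem}

Thus for $\psi(h)=h^{-\omega}$ the dimension is $(n+1)/\omega-m$ when $\omega>1+1/n$ is close enough to $1+1/n$. We do not determine the best $s_0$ in general. For planar curves we obtain the upper bound in the whole range considered in \cite{BLW}, by extending the estimates of M.~Huxley \cite{Hux} and of R.~Vaughan and S.~Velani \cite{VV} to local fields.

\begin{theorem}\label{t4}
Let $f(x)=(x,\phi(x))$, where $\phi$ is of class $C^2$ and $\phi''(x^0)\ne0$. Then there is a ball $B_0$ about $x^0$ such that for all $Q\ge1$, $0<\delta\le1$ and $\ve>0$
\begin{multline}\label{e:hux}
\#\{r\in k^2:H(r)\le Q,\ |f(x)-r|_v<\delta\text{ for some }x\in B_0\}\\
\ll_\ve\delta Q^3+Q^{1+\ve}.
\end{multline}
Moreover, $\cH^s(\cS(\psi)\cap B_0)=0$ whenever $s>1/2$ and the sum \eqref{e:jar} converges.
\end{theorem}

Together with the lower bound of \cite[Theorem~2.10]{BLW} this gives the following.

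\begin{corollary}
Let $k=\QQ$, $S=\{p\}$, $U\subset\ZZ_p$ and $f(x)=(x,\phi(x))$, where $\phi:U\to\ZZ_p$ is of class $C^2$ and $\phi''$ has no zeros. If $\psi(h)=h^{-\omega}$ and $3/2<\omega<2$, then $\dim\cS(\psi)=3/\omega-1$.
\end{corollary}

Several ideas in the proofs are known. The division of a manifold into a generic part, which is linearised and treated by the geometry of numbers, and a special part of small measure is taken from \cite{BY}. The special part is estimated by the non-divergence theorem of \cite{KM,KT}. The passage from a measure estimate to a regular system of points follows \cite{Ber99,BBK}.

The argument of \cite{BY} depends on the estimates for skew gradients in \cite{BKM}. We avoid them by following a tangent line only slightly beyond the scale of approximation. The derivative of $f_v$ can then be treated as a constant in the non-divergence argument, and only linear combinations of $1,f_{v,1},\dots,f_{v,n}$ occur. A single estimate, Proposition~\ref{p1}, then yields both parts of Theorems~\ref{t1}--\ref{t3}.

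\section{\bf Reduction of Theorems~\ref{t1} and \ref{t2}}\label{s:red}

A ball in $\prod_{v\in S}k_v^{d_v}$ will mean a product of balls of equal radius in the usual maximum metrics. Let $e_v$ be the first basis vector of $k_v^{d_v}$, and let a prime on a function denote its derivative in the direction $e_v$.

The theorems are local. We fix a point at which all $f_v$ are admissible, a small ball $V=\prod V_v$ about it, and the concentric ball $B_0$ of half the radius. We may assume that Definition~\ref{def} holds on each $V_v$, that $f_v$ and $f_v'$ are bounded and Lipschitz there, and that
\begin{equation}\label{e:tay}
|f_v(x+he_v)-f_v(x)-hf_v'(x)|_v\ll|h|_v^2\qquad(x,\ x+he_v\in V_v).
\end{equation}
Implied constants may depend on $k$, $S$, the maps $f_v$ and $V$. We often use that every positive number is within a bounded factor of a value of $|\cdot|_v$.

Let $\Ad$ be the ring of adeles of $k$. For $g=(g_v)\in GL_N(\Ad)$ let $g^*$ be the inverse transpose of $g$, and put
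$$
|g|=\prod_v|\det g_v|_v,\qquad H_g(y)=\prod_v|g_vy|_v,
$$
$$
\lambda(g)=|g|^{-1/N}\min_{y\in k^N\smallsetminus\{0\}}H_g(y),\qquad\Lambda(g)=\min(\lambda(g),\lambda(g^*)).
$$
The minimum exists by Northcott's theorem. Multiplying $g$ by a scalar does not change $\lambda(g)$. Components $g_v$ that we do not specify are the identity.

For $x\in V_v$ and $y=(y_0,\dots,y_n)$ put $l_i=y_i-f_{v,i}(x)y_0$, and define a unipotent matrix $M_v(x)$ by
$$
M_v(x)y=\big(y_0,\ l_1,\ l_2-f_{v,2}'(x)l_1,\ \dots,\ l_n-f_{v,n}'(x)l_1\big).
$$
This matrix and its inverse are bounded. Writing the scalar product $z\cdot y$ in these coordinates, we find
$$
M_v(x)^*z=\big(F_{z,v}(x),\ F_{z,v}'(x),\ z_2,\dots,z_n\big).
$$
Given non-zero $\sigma_v,\tau_v\in k_v$ $(v\in S)$ and $x\in V$, define $G(x)=G_{\sigma,\tau}(x)$ and $\Delta$ by
$$
G_v(x)=\diag(1,\sigma_v^{-1},\tau_v^{-1},\dots,\tau_v^{-1})M_v(x_v)\quad(v\in S),\qquad\Delta=\prod_{v\in S}|\tau_v|_v.
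$$

\begin{proposition}\label{p1}
There are constants $\eta\in(0,1]$ and $C_1>0$ with the following property. Let $B\subset B_0$ be a ball, let $\Delta$ be sufficiently small in terms of $B$, and let $1\le|\sigma_v/\tau_v|_v\le\Delta^{-\eta}$ for all $v\in S$. Then for every $\ve>0$
$$
\mu\{x\in B:\Lambda(G_{\sigma,\tau}(x))<\ve\}\le C_1\big(\ve^N\mu(B)+\Delta^\eta\big).
$$
\end{proposition}

\begin{proof}[Proof of the convergence parts of Theorems~\ref{t1} and \ref{t2} modulo Proposition~\ref{p1}]
By monotonicity, for any $\nu>0$,
\begin{equation}\label{e:cond}
\sum_hh^n\Psi(h)^\nu<\infty\quad\Longleftrightarrow\quad\sum_t2^{tN}\Psi(2^t)^\nu<\infty.
\end{equation}
Let $Q=2^t$ and choose $\sigma_v=\tau_v$ with $|\tau_v|_v\asymp\psi_v(Q)$. Then $\Delta\asymp\Psi(Q)$ and $|G(x)|=\Delta^{-n}$.

Suppose that \eqref{e:sim} holds with $Q\le H(r)<2Q$, and let $y=(1,r)$. For $v\in S$ we have $|G_v(x)y|_v\ll1\le|y|_v$. Hence $H_{G(x)}(y)\ll Q$ and
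\begin{equation}\label{e:small}
\lambda(G(x))\ll Q\Delta^{n/N}.
\end{equation}
By Proposition~\ref{p1}, for large $t$ the set of such $x\in B_0$ has measure $\ll Q^N\Psi(Q)^n+\Psi(Q)^\eta$. The first term is summable over $t$ by \eqref{e:cond}. It follows that $\Psi(Q)\ll Q^{-N/n}$, so the second term is summable too. There are only finitely many points of bounded height, and so $\cS(\psi)\cap B_0$ is null by the Borel--Cantelli lemma.

If \eqref{e:dual} holds with $Q\le H(z)<2Q$, then $|G_v(x)^*z|_v\ll|\tau_v|_v|z|_v$ for $v\in S$. Hence $\lambda(G(x)^*)\ll Q\Delta^{1/N}$. These $x$ have measure $\ll Q^N\Psi(Q)+\Psi(Q)^\eta$, and we conclude in the same way.
\end{proof}

The divergence parts need two more statements. Given $Q\ge1$ and positive numbers $\delta=(\delta_v)_{v\in S}$, let $A(Q,\delta)$ be the set of $x\in V$ for which there is $r\in k^n$ with
$$
H(r)\le Q,\qquad|f_v(x_v)-r|_v\le\delta_v\quad(v\in S).
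$$
Let $A^*(Q,\delta)$ be the set of $x\in V$ for which there is $z\in\PP^n(k)$ with
$$
H(z)\le Q,\qquad|F_{z,v}(x_v)|_v\le\delta_v|z|_v\quad(v\in S).
$$

\begin{proposition}\label{p2}
There is a constant $C_2\ge1$ with the following property. Let $B\subset B_0$ be a ball, let all $\delta_v$ be sufficiently small in terms of $B$, let $w\in S$ and $1\le L\le\delta_w^{-\eta/2}$. If $Q^NL\prod\delta_v^n\ge C_2$, then the points
$$
\gamma+he_w,\qquad\gamma\in A(Q,C_2\delta),\quad|h|_w\le C_2L\delta_w,
$$
cover a subset of $B$ of measure at least $\frac12\mu(B)$. If $Q^NL\prod\delta_v\ge C_2$, then the same holds with $A^*$ in place of $A$.
\end{proposition}

For $w\in S$ and $\rho>0$ let $P_w(\rho,\delta)$ be the box consisting of the points $x=(x_{v,i})$ such that $|x_{w,1}|_w\le\rho$ and $|x_{v,i}|_v\le\delta_v$ for $(v,i)\ne(w,1)$.

\begin{proposition}\label{p3}
Let $w\in S$ and $0<\kappa<1$. For each $v\in S$ let $(\delta_{v,j})_{j\ge1}$ be a positive non-increasing sequence tending to $0$. Let $\rho_j>0$ and $0<a_j\le1$ satisfy
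$$
\rho_{j+1}\le\kappa\rho_j,\qquad\rho_j/a_j\to0,\qquad\sum_ja_j=\infty.
$$
Suppose that the sets $\Gamma_j$ are such that, for every ball $B\subset B_0$ and all large $j$, the set $\Gamma_j+P_w(\rho_j/a_j,\delta_j)$ covers at least half of $B$. Then almost every point of $B_0$ lies in $\Gamma_j+P_w(\rho_j,\delta_j)$ for infinitely many $j$.
\end{proposition}

When there are several places, no single $\psi_v$ need decrease regularly. The next lemma deals with this.

\begin{lemma}\label{L:sel}
Let $0<\nu\le n$ and $\sum h^n\Psi(h)^\nu=\infty$. Then there are $w\in S$, numbers $Q_j\ge1$ and positive non-increasing sequences $(\delta_{v,j})_{j\ge1}$, $v\in S$, such that
$$
\delta_{v,j}=o(\psi_v(Q_j)),\qquad\delta_{w,j+1}\le2^{-1/|S|}\delta_{w,j},
$$
and the numbers $a_j=Q_j^N\prod_{v\in S}\delta_{v,j}^\nu$ satisfy $\delta_{w,j}^{\eta/4}\le a_j\le1$ and $\sum a_j=\infty$.
\end{lemma}

\begin{proof}
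By \eqref{e:cond}, we can choose $\ve_t\le1$ decreasing to $0$ so slowly that, with
$$
\chi_{v,t}=\ve_t\psi_v(2^t),\qquad\chi_t=\prod_{v\in S}\chi_{v,t},\qquad b_t=2^{tN}\chi_t^\nu,
$$
we have $\sum b_t=\infty$. We shall take $Q_j=2^{t_j}$ for a suitable sequence $t_j$.

Suppose that $b_t>1$ infinitely often. Choose such indices $t_j$ one after another, and numbers $\delta_{v,j}\le\chi_{v,t_j}$ for which $a_j=1$. Since $\chi_{v,t}\to0$, we can take $t_{j+1}$ so large that $\chi_{v,t_{j+1}}\le\delta_{v,j}/2$ for all $v$. Then any $w$ will do.

Now suppose that $b_t\le1$ for all large $t$. Let $\mathcal T$ be the set of $t$ with $\chi_{t+1}\le\chi_t/2$. For $t\notin\mathcal T$ we have $b_{t+1}>2^{N-\nu}b_t\ge2b_t$. So every maximal run of indices outside $\mathcal T$ is finite, and the sum of $b_t$ over the run is at most the term that follows it. Therefore $\sum_{t\in\mathcal T}b_t=\infty$.

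For each $t\in\mathcal T$ there is $w\in S$ with $\chi_{w,t+1}\le2^{-1/|S|}\chi_{w,t}$. Fix $w$ such that the sum of $b_t$ over the corresponding indices diverges. Along these indices $\chi_{w,t}$ decreases geometrically, so we may discard those with $b_t<\chi_{w,t}^{\eta/4}$, and also the finitely many with $b_t>1$. Let $t_j$ be the remaining indices and put $\delta_{v,j}=\chi_{v,t_j}$.
\end{proof}

\begin{proof}[Proof of the divergence parts of Theorems~\ref{t1} and \ref{t2} modulo Propositions~\ref{p2} and \ref{p3}]
Apply Lemma~\ref{L:sel} with $\nu=n$. Put
$$
L_j=C_2/a_j,\qquad\Gamma_j=A(Q_j,C_2\delta_j),\qquad\rho_j=C_2^2\delta_{w,j}.
$$
For large $j$ we have $1\le L_j\le\delta_{w,j}^{-\eta/2}$. Also $Q_j^NL_j\prod\delta_{v,j}^n=C_2$ and $\rho_j/a_j=C_2L_j\delta_{w,j}\to0$. So Proposition~\ref{p2} provides the covering hypothesis of Proposition~\ref{p3}.

The maps $f_v$ are Lipschitz. Hence for almost every $x\in B_0$ and infinitely many $j$ there is $r_j\in k^n$ with $H(r_j)\le Q_j$ and
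$$
|f_v(x_v)-r_j|_v\ll\delta_{v,j}=o(\psi_v(Q_j))\qquad(v\in S).
$$
By monotonicity, $r_j$ satisfies \eqref{e:sim} when $j$ is large. Infinitely many of the $r_j$ are different unless $f_w(x_w)\in k^n$, which happens on a null set.

For Theorem~\ref{t2} take $\nu=1$ and use $A^*$ instead of $A$. The points excluded at the last step are now those with $F_{z,w}(x_w)=0$ for some $z\in\PP^n(k)$. They form a null set, since each $F_{z,w}$ is good and not identically zero.
\end{proof}

\section{\bf Reduction of Theorem~\ref{t3}}

We take $s_0=d-\eta/4$.

\begin{proof}[Proof of the convergence part of Theorem~\ref{t3} modulo Proposition~\ref{p1}]
Let $Q=2^t$ be large and $\delta=\psi(Q)$. Take a maximal $\delta$-separated set of points $x\in B_0$ for which \eqref{e:sim} has a solution with $Q\le H(r)<2Q$. The $\delta$-neighbourhoods of these points in $B_0$ have measure $\gg\delta^d$ and bounded overlap, and \eqref{e:small} holds on them. By Proposition~\ref{p1} their number is $\ll\delta^{-d}(Q^N\delta^n+\delta^\eta)$. They cover all the $x$ in question, and the sum of the $s$th powers of their diameters is
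$$
\ll Q^N\psi(Q)^{s+m}+\psi(Q)^{s-d+\eta}.
$$
The first term is summable over $t$ by \eqref{e:cond}. So is the second, because $s-d+\eta>0$ and $\psi(Q)\ll Q^{-N/(s+m)}$. Therefore $\cH^s(\cS(\psi)\cap B_0)=0$.
\end{proof}

For divergence we use the following case of the mass transference principle \cite[Theorem~3]{BV}. Let $0<s'<1$, let $c_i\in k_v$, let $r_i\to0$, and let $I\subset k_v$ be a disc. If almost every $x\in I$ satisfies $|x-c_i|_v\le r_i^{s'}$ for infinitely many $i$, then the set of $x\in I$ satisfying $|x-c_i|_v\le r_i$ for infinitely many $i$ has infinite $\cH^{s'}$-measure.

\begin{proof}[Proof of the divergence part of Theorem~\ref{t3} modulo Propositions~\ref{p2} and \ref{p3}]
Apply Lemma~\ref{L:sel} with $\nu=s+m$. Put $s'=s-d+1\in(0,1)$ and
$$
L_j=C_2\delta_j^{s-d}/a_j,\qquad\Gamma_j=A(Q_j,C_2\delta_j),\qquad\rho_j=C_2^2\delta_j^{s'}.
$$
As $d-s<\eta/4$, we have $1\le L_j\le\delta_j^{-\eta/2}$ for large $j$. Also $Q_j^NL_j\delta_j^n=C_2$ and $\rho_j/a_j=C_2L_j\delta_j$. By Propositions~\ref{p2} and \ref{p3}, almost every point of $B_0$ lies in infinitely many of the sets $\Gamma_j+P_v(\rho_j,\delta_j)$.

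Write $x=(x_1,\tilde x)$ and $B_0=I\times\tilde B$. By Fubini's theorem, for almost every $\tilde x\in\tilde B$, almost every $x_1\in I$ satisfies $|x_1-\gamma_1|_v\le\rho_j$ for infinitely many $j$, with some $\gamma\in\Gamma_j$ such that $|\tilde\gamma-\tilde x|_v\le\delta_j$. Fix such an $\tilde x$. For each $j$ replace the set of these $\gamma_1$ by a finite $\delta_j$-dense subset. This only requires multiplying $\rho_j$ by a constant.

By the mass transference principle, the $x_1\in I$ with $|x_1-\gamma_1|_v\ll\delta_j$ for infinitely many $j$ form a set of infinite $\cH^{s'}$-measure. As in \S\ref{s:red}, $(x_1,\tilde x)\in\cS(\psi)$ for all such $x_1\notin k$.

This finishes the proof if $d=1$. If $d>1$, note that a set of diameter $r$ meets the line $\tilde x=\mathrm{const}$ only for a set of $\tilde x$ of measure $\ll r^{d-1}$. By Fatou's lemma, a set of finite $\cH^s$-measure therefore meets almost every such line in a set of finite $\cH^{s'}$-measure. Hence $\cH^s(\cS(\psi)\cap B_0)=\infty$.
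\end{proof}

\section{\bf Auxiliary statements}

For $g\in GL_N(\Ad)$ put $\Pi(g)=\{y\in k^N:|g_vy|_v\le1\text{ for all }v\}$.

\begin{lemma}\label{L:mink}
There are constants $c_0>0$ and $0<c_1\le1$, depending only on $k$ and $N$, such that for every $g$:
\begin{enumerate}
\item[(i)] $\lambda(g)\le c_0$;
\item[(ii)] if $y\in k^N\smallsetminus\{0\}$ and $H_g(y)\le c_1$, then a non-zero multiple of $y$ lies in $\Pi(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The adelic form of Minkowski's theorem says that $\Pi(g)\ne\{0\}$ if $|g|$ is less than a certain constant. It follows from the box principle in the compact group $(\Ad/k)^N$; see \cite[\S14]{Cas}. To get (i), multiply $g$ by a scalar so that $|g|\asymp1$ is less than this constant. To get (ii), apply the theorem in dimension one to an idele whose components have absolute values $|g_vy|_v$.
\end{proof}

\begin{lemma}\label{L:poi}
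Let $w\in S$ and $0<c\le1$. Then, in any dimension $N\ge1$,
$$
\#\Pi(g)\ll_c|g|^{-1}\,\#\{z\in\Pi(g^*):|g_w^*z|_w\le c\}.
$$
In particular, $\#\Pi(g)\ll|g|^{-1}$ if $H_{g^*}(z)\ge1$ for all non-zero $z\in k^N$.
\end{lemma}

\begin{proof}
Let $\Omega=\{y\in\Ad^N:|y_v|_v\le1\text{ for all }v\}$, and let $\chi$ be a non-trivial character of $\Ad/k$. As $\Omega$ is compact, there is a compact neighbourhood $W$ of $0$ in $\Ad^N$ such that $\operatorname{Re}\chi(y\cdot z)\ge1/2$ for $y\in\Omega$, $z\in W$, and
$$
W-W\subset\{z\in\Omega:|z_w|_w\le c\}.
$$
Take a Schwartz--Bruhat function $\varphi\ge0$ with support in $W$ and integral $2$, and put $\Phi=|\hat\varphi|^2$. Then $\Phi\ge0$, $\Phi\ge1$ on $\Omega$, and $\hat\Phi$ is bounded and supported in $W-W$. The first assertion follows from Poisson's formula
$$
\sum_{y\in k^N}\Phi(gy)=|g|^{-1}\sum_{z\in k^N}\hat\Phi(g^*z).
$$
For the second take $c=1/2$.
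\end{proof}

\begin{lemma}\label{L:plane}
Let $N=3$, $|g|=1$ and $R\ge1$. Then
$$
\#\{y\in\PP^2(k):H_g(y)\le R\}\ll R^3+R^2/\lambda(g^*).
$$
\end{lemma}

\begin{proof}
Fix $w\in S$. Obtain $\tilde g$ from $g$ by multiplying $g_w$ by a scalar whose absolute value is at most $c_1/R$ and is $\asymp1/R$. By Lemma~\ref{L:mink}, every point to be counted has a representative in $\Pi(\tilde g)$. We may assume that $\Pi(\tilde g)$ contains two independent vectors, for otherwise there is at most one point.

Let $c$ be a small constant, and let $z\in\Pi(\tilde g^*)$ satisfy $|\tilde g_w^*z|_w\le c$. For $y\in\Pi(\tilde g)$ we have $\prod_v|y\cdot z|_v\ll c$, and so $y\cdot z=0$ by the product formula. Thus all such $z$ are multiples $az^0$, $a\in k$, of one non-zero vector $z^0$.

The factors $a$ satisfy $|a|_v\le|\tilde g_v^*z^0|_v^{-1}$ for all $v$. If $H_{\tilde g^*}(z^0)>1$, then $a=0$. Otherwise, by Lemma~\ref{L:poi} in dimension one, their number is $\ll1/H_{\tilde g^*}(z^0)\ll1/(R\lambda(g^*))$. Since $|\tilde g|\asymp R^{-3}$, Lemma~\ref{L:poi} in dimension three gives the result.
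\end{proof}

The next lemma is the combinatorial form of the non-divergence theorem. It is \cite[Theorem~4.1]{KM}, extended in \cite[\S5]{KT} to Besicovitch spaces with a uniformly Federer measure. Our space is the product of a finite-dimensional real normed space and of vector spaces over ultrametric local fields, and so is of this kind \cite[\S1]{KT}.

\begin{lemma}\label{L:KM}
Let $\mathfrak P$ be a partially ordered set whose chains have at most $n$ elements. Let $B$ be a ball in $\prod_{v\in S}k_v^{d_v}$ and $\hat B$ the concentric ball of $3^n$ times the radius. For $W\in\mathfrak P$ let $\varphi_W\ge0$ be continuous and $(C,\alpha)$-good on $\hat B$, with $\sup_B\varphi_W\ge1$. Suppose that for each $x\in\hat B$ only finitely many $W$ satisfy $\varphi_W(x)<1$. Let $0<\delta\le1$. Then for all $x\in B$ outside a set of measure $\ll_{C,\alpha}\delta^\alpha\mu(B)$ there is a chain $\Sigma\subset\mathfrak P$, possibly empty, such that $\delta\le\varphi_W(x)\le1$ for $W\in\Sigma$, and $\varphi_W(x)\ge1$ for every $W\notin\Sigma$ that is comparable with all elements of $\Sigma$.
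\end{lemma}

Finally we describe how $G(x)$ changes along $e_w$. For $u\in k_w$ let $E_u\in GL_N(k_w)\subset GL_N(\Ad)$ be the matrix
$$
E_u(\xi_0,\xi_1,\xi_2,\dots,\xi_n)=(\xi_0,\xi_1+u\xi_0,\xi_2,\dots,\xi_n).
$$

\begin{lemma}\label{L:shift}
Let $x$ and $\bar x=x-\sigma_wue_w$ lie in $V$, and suppose that $|\sigma_w|_w^2\le|\tau_w|_w$ and $|\sigma_wu|_w^2\le|\tau_w|_w$. Then $G(\bar x)=\Theta E_uG(x)$, where $\Theta\in GL_N(k_w)$ and $\Theta^{-1}$ have entries $\ll1$.
\end{lemma}

\begin{proof}
Omit the index $w$. Put $h=-\sigma u$, $\xi=G(x)y$ and $\bar\xi=G(\bar x)y$. From the definition of $M$ we get $\bar\xi_0=\xi_0$, $\bar\xi_1=\xi_1+u\xi_0$ and, for $i\ge2$,
$$
\tau(\bar\xi_i-\xi_i)=-\big(f_i(\bar x)-f_i(x)-hf_i'(x)\big)\xi_0-\big(f_i'(\bar x)-f_i'(x)\big)\sigma\bar\xi_1.
$$
The coefficients of $\xi_0$ and $\bar\xi_1$ are $\ll|h|^2\le|\tau|$ and $\ll|h\sigma|\le|\tau|$ respectively. So $\Theta$ is unipotent and bounded.
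\end{proof}

\section{\bf Proof of Proposition~\ref{p1}}

We first prove a version of the proposition with a small exponent in place of $N$.

\begin{lemma}\label{L:rough}
There are $\eta_1,\beta>0$ with the following property. Let $\Delta$ be sufficiently small and let $b=(b_v)_{v\in S}$ consist of diagonal matrices whose diagonal entries have absolute values between $\Delta^{\eta_1}$ and $\Delta^{-\eta_1}$. Then for all $\delta>0$
$$
\mu\{x\in B_0:\Lambda(bG_{\tau,\tau}(x))<\delta\}\ll\delta^\beta.
$$
\end{lemma}

\begin{proof}
Put $K=\Delta^{-\eta_1}$. Below, $c$ denotes positive constants that do not depend on $\eta_1$. Cover $B_0$ by balls of radius $K^{-2}$ with centres in $B_0$ and total measure $\ll1$. It suffices to prove the bound $\ll\delta^\beta\mu(B)$ on one such ball $B=\prod B_v$. Let $x^*$ be its centre. For small $\Delta$ we have $\hat B\subset V$.

Write $M_v(x)=Z_v(x)Y_v(x)$, where $Y_v(x)y=(y_0,l_1,\dots,l_n)$ and $Z_v(x)$ subtracts $f_{v,i}'(x)$ times coordinate $1$ from coordinate $i$, for $i\ge2$. The matrix $D_v=\diag(1,\tau_v^{-1},\dots,\tau_v^{-1})$ commutes with $Z_v(x)$. Hence
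$$
bG_{\tau,\tau}(x)=\big(bZ(x)Z(x^*)^{-1}b^{-1}\big)\,g(x),\qquad g(x)=bZ(x^*)DY(x).
$$
For $x\in B$ the entries of $Z_v(x_v)Z_v(x_v^*)^{-1}-I$ are $\ll K^{-2}$. So the first factor is unipotent and bounded, and $\Lambda(bG_{\tau,\tau}(x))\asymp\Lambda(g(x))$.

Let $\mathfrak P$ be the set of non-zero proper subspaces of $k^N$, ordered by inclusion. If $W\in\mathfrak P$ has dimension $j$ and Pl\"ucker vector $\zeta\in\bigwedge^jk^N$, put
$$
\varphi_W(x)=|g(x)|^{-j/N}\prod_v|g_v(x)\zeta|_v.
$$
Here $|g(x)|=|b|\Delta^{-n}$ does not depend on $x$. We check the hypotheses of Lemma~\ref{L:KM}.

The finiteness condition is Northcott's theorem. For $I\subset\{0,\dots,n\}$ with $\#I=j$, the coordinate $(Y_v(x_v)\zeta)_I$ equals $\zeta_I$ if $0\in I$, and equals
\begin{equation}\label{e:wedge}
\zeta_I+\sum_{i\in I}\pm f_{v,i}(x_v)\,\zeta_{(I\smallsetminus\{i\})\cup\{0\}}
\end{equation}
if $0\notin I$. So every coordinate of $g_v(x)\zeta$ is a linear combination of $1,f_{v,1},\dots,f_{v,n}$, and $|g_v(x)\zeta|_v$ is a $(C,\alpha)$-good function of $x_v$. The factors with $v\in S$ depend on separate variables. If their product is less than $\ve$ times its supremum on a ball, then some factor is less than $\ve^{1/|S|}$ times its own supremum. Thus $\varphi_W$ is $(|S|C,\alpha/|S|)$-good on $V$.

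It remains to bound $\sup_B\varphi_W$ from below. For $z\in k_v^N$, linear independence gives $\sup_{V_v}|F_{z,v}|_v\gg|z|_v$. Applying the definition of a good function to the ball $V_v$, we deduce that
$$
\sup_{B_v}|F_{z,v}|_v\gg\mu(B_v)^{1/\alpha}|z|_v\gg K^{-c}|z|_v.
$$
Since $j\le n$, every coordinate of $\zeta$ occurs, up to sign, as a coefficient in one of the functions \eqref{e:wedge}. The matrix $D_v$ multiplies these functions by $\tau_v^{-j}$. The inverse of $b_vZ_v(x_v^*)$ has norm $\ll K^j$ on $\bigwedge^jk_v^N$. Therefore
$$
\sup_{B_v}|g_v(x)\zeta|_v\gg K^{-c}|\tau_v|_v^{-j}|\zeta|_v\qquad(v\in S).
$$
As $H(\zeta)\ge1$, we obtain
$$
\sup_B\varphi_W\gg K^{-c}\Delta^{jn/N}\Delta^{-j}H(\zeta)\ge K^{-c}\Delta^{-1/N}.
$$
With $\eta_1=1/(2cN)$ this gives $\sup_B\varphi_W\ge1$ for small $\Delta$.

Let $0<\delta\le1$ and $\beta=\alpha/|S|$. By Lemma~\ref{L:KM}, a chain $\Sigma$ exists for all $x\in B$ outside a set of measure $\ll\delta^\beta\mu(B)$. Add to $\Sigma$ the spaces $0$ and $k^N$, for which $\varphi=1$. Given $y\ne0$, let $W$ be the largest member of the chain that does not contain $y$. Then $W+ky$ is comparable with all members, and so
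$$
\delta\le\varphi_{W+ky}(x)\ll\varphi_W(x)\,|g(x)|^{-1/N}H_{g(x)}(y)\le|g(x)|^{-1/N}H_{g(x)}(y).
$$
Thus $\lambda(g(x))\gg\delta$.

By Jacobi's identity for complementary minors, $\varphi_W(x)$ does not change if $g$ and $W$ are replaced by $g^*$ and the annihilator $W^\perp$. The same argument with the chain of annihilators gives $\lambda(g(x)^*)\gg\delta$. Multiplying $\delta$ by a constant, we get the lemma.
\end{proof}

The next lemma supplies the exponent $N$. It does not involve the manifolds. Given $w\in S$ and $\theta\in k_w\smallsetminus\{0\}$, put $T=|\theta|_w$ and define two elements of $GL_N(k_w)$:
$$
b_0=\diag(\theta,\theta^{-2},1,\dots,1),\qquad b_1=\diag(\theta^2,\theta^{-1},1,\dots,1).
$$

\begin{lemma}\label{L:line}
Let $T$ be sufficiently large and let $g\in GL_N(\Ad)$ satisfy
\begin{equation}\label{e:gen}
\Lambda(b_0g)\ge T^{-1/(2N)},\qquad\Lambda(b_1g)\ge T^{-1/(2N)}.
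\end{equation}
Then for every $\ve>0$
$$
\mu\{u\in k_w:|u|_w\le T^3,\ \Lambda(E_ug)<\ve\}\ll(\ve^N+T^{-1/2})T^3.
$$
\end{lemma}

\begin{proof}
We may assume that $T^{-1/(2N)}\le\ve\le1$. Let $\pi\in GL_N(k_w)$ interchange coordinates $0$ and $1$. Then $\pi E_u^*\pi=E_{-u}$, $\pi b_0^*\pi=b_1$ and $\pi b_1^*\pi=b_0$. So $\pi g^*$ also satisfies \eqref{e:gen}, and $\lambda((E_ug)^*)=\lambda(E_{-u}\pi g^*)$. It is therefore enough to treat the inequality $\lambda(E_ug)<\ve$.

Multiply $g_w$ by a scalar so that
\begin{equation}\label{e:norm}
1\ll\ve|g|^{1/N}\le c_1.
\end{equation}
If $|u|_w\le T^3$ and $\lambda(E_ug)<\ve$, then by Lemma~\ref{L:mink} there is a non-zero $y\in\Pi(E_ug)$. Let $\mathcal Y$ be the set of all non-zero vectors lying in $\Pi(E_ug)$ for some $u$ with $|u|_w\le T^3$. For $y\in\mathcal Y$ and $\xi=g_wy$ we have $|g_vy|_v\le1$ for $v\ne w$ and
\begin{equation}\label{e:xi}
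|\xi_1|_w\le4\max(1,T^3|\xi_0|_w),\qquad|\xi_i|_w\le1\quad(i\ne1).
\end{equation}
A given $y$ serves only those $u$ for which $|\xi_1+u\xi_0|_w\le1$. So the measure to be estimated is
\begin{equation}\label{e:sum}
\ll\sum_{y\in\mathcal Y}|\xi_0|_w^{-1}.
\end{equation}

Suppose that $|\xi_0|_w\le T^{-2}$ for some $y\in\mathcal Y$. Then $H_{b_1g}(y)\le4$ by \eqref{e:xi}. As $|b_1|=T$, \eqref{e:norm} gives $\lambda(b_1g)\ll\ve T^{-1/N}$. This contradicts \eqref{e:gen} for large $T$. Hence $|\xi_0|_w>T^{-2}$ for all $y\in\mathcal Y$.

For $T^{-1}\le\kappa\le1$ let $\mathcal Y(\kappa)$ consist of the $y\in\mathcal Y$ with $|\xi_0|_w\le\kappa$. Choose $\beta_0,\beta_1\in k_w$ of the largest absolute values not exceeding $\kappa^{-1}$ and $(4T^3\kappa)^{-1}$ respectively, and put $b=\diag(\beta_0,\beta_1,1,\dots,1)$. By \eqref{e:xi}, $\mathcal Y(\kappa)\subset\Pi(bg)$. We have $|\beta_0|_w\le T$, $|\beta_1|_w\le T^{-2}$ and $|b_0|=T^{-1}$. So by \eqref{e:gen} and \eqref{e:norm}, for every non-zero $z\in k^N$,
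$$
H_{(bg)^*}(z)\ge H_{(b_0g)^*}(z)\ge T^{-1/(2N)}(T/|g|)^{1/N}\ge\ve T^{1/(2N)}\ge1.
$$
Lemma~\ref{L:poi} now gives
$$
\#\mathcal Y(\kappa)\ll|bg|^{-1}\ll\ve^NT^3\kappa^2.
$$

The terms of \eqref{e:sum} with $\kappa/2<|\xi_0|_w\le\kappa$, where $\kappa=2^{-i}\ge T^{-1}$, contribute $\ll\ve^NT^32^{-i}$. The terms with $T^{-2}<|\xi_0|_w\le T^{-1}$ contribute at most $T^2\#\mathcal Y(T^{-1})\ll\ve^NT^3$. Summing over $i\ge0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p1}]
Choose $w\in S$ with $|\tau_w|_w\le\Delta^{1/|S|}$. Put
$$
\eta_2=\min\Big(\frac{\eta_1}3,\frac1{8|S|}\Big),\qquad\eta=\eta_2\min\Big(\frac12,\frac\beta{2N}\Big),
$$
and take $\theta\in k_w$ of the largest absolute value $T\le\Delta^{-\eta_2}$.

Both $b_0G_{\sigma,\tau}(x)$ and $b_1G_{\sigma,\tau}(x)$ have the form $bG_{\tau,\tau}(x)$ with $b$ as in Lemma~\ref{L:rough}. So the set $\cE$ of $x\in B_0$ for which $g=G(x)$ fails \eqref{e:gen} has measure $\ll T^{-\beta/(2N)}\ll\Delta^\eta$.

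Put $\rho=T^3|\sigma_w|_w$. Then
$$
|\sigma_w|_w\le\rho\le\Delta^{-4\eta_2}|\tau_w|_w\le|\tau_w|_w^{1/2}.
$$
Let $x\in B\smallsetminus\cE$. By Lemma~\ref{L:shift}, $\Lambda(G(x-\sigma_wue_w))\asymp\Lambda(E_uG(x))$ for $|u|_w\le T^3$. Hence, by Lemma~\ref{L:line},
\begin{equation}\label{e:disc}
\mu\{h\in k_w:|h|_w\le\rho,\ \Lambda(G(x+he_w))<\ve\}\ll(\ve^N+T^{-1/2})\rho.
\end{equation}

Consider a line parallel to $e_w$ that meets $B$ in a disc $I$. Take a maximal $\rho$-separated subset of $I\smallsetminus\cE$. If $\Delta$ is small in terms of $B$, this subset has $\ll\mu(I)/\rho$ points, and the discs of radius $\rho$ about them cover $I\smallsetminus\cE$. Apply \eqref{e:disc} to each disc and integrate over the lines. We get
$$
\mu\{x\in B:\Lambda(G(x))<\ve\}\ll(\ve^N+T^{-1/2})\mu(B)+\mu(\cE)\ll\ve^N\mu(B)+\Delta^\eta,
$$
with an implied constant independent of $B$.
\end{proof}

\section{\bf Proof of Proposition~\ref{p2}}

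For each $v\in S$ fix $\theta_v\in k_v$ with $|\theta_v|_v\ge1$ and $C_1(2c_0)^N|\theta_v|_v^{-1}\le1/(4|S|)$. In each of the two cases below we define $G=G_{\sigma,\tau}$ and, for every $v\in S$, a modification $G^{(v)}$ of it. The parameters of $G^{(v)}$ will satisfy the hypotheses of Proposition~\ref{p1} when the $\delta_v$ are small. By that proposition, the set $B'$ of $x\in B$ with
\begin{equation}\label{e:good}
\Lambda(G^{(v)}(x))\ge2c_0|\theta_v|_v^{-1/N}\qquad(v\in S)
\end{equation}
then has measure at least $\frac12\mu(B)$. We show that every $x\in B'$ has the required form. All implied constants in this section are independent of $B$.

\smallskip
{\em The sets $A$.} Choose $|\tau_v|_v\asymp\delta_v$ for all $v\in S$, put $\sigma_v=\tau_v$ for $v\ne w$, and choose $\sigma_w$ with $1\le|\sigma_w/\tau_w|_w\asymp L$. Then $|G(x)|^{-1}\asymp L\prod\delta_v^n$. Obtain $G^{(v)}$ by multiplying $\sigma_v$ and $\tau_v$ by $\theta_v$ at the single place $v$. Since $L\ll\Delta^{-\eta/2}$, Proposition~\ref{p1} applies to $G^{(v)}$.

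Let $x\in B'$. By Lemma~\ref{L:mink}, there is $y\ne0$ with $H_{G(x)}(y)\le c_0|G(x)|^{1/N}$. Suppose that $|\theta_vy_0|_v\le|G_v(x)y|_v$ for some $v\in S$. Then
$$
H_{G^{(v)}(x)}(y)\le|\theta_v|_v^{-1}H_{G(x)}(y),\qquad|G^{(v)}(x)|=|\theta_v|_v^{-n}|G(x)|.
$$
This gives $\lambda(G^{(v)}(x))\le c_0|\theta_v|_v^{-1/N}$, contrary to \eqref{e:good}. Therefore
\begin{equation}\label{e:y0}
|G_v(x)y|_v\ll|y_0|_v\qquad(v\in S).
\end{equation}
In particular $y_0\ne0$. Put $r=(y_1/y_0,\dots,y_n/y_0)$. As $|\sigma_v|_v,|\tau_v|_v\le1$,
$$
H(r)\ll H_{G(x)}(y)\ll\Big(L\prod\delta_v^n\Big)^{-1/N}\le C_2^{-1/N}Q.
$$

For $v\ne w$, \eqref{e:y0} gives $|f_v(x_v)-r|_v\ll\delta_v$. Put $h=x_{w,1}-r_1$ and $\gamma=x-he_w$. For $v=w$, \eqref{e:y0} gives
$$
|h|_w\ll L\delta_w,\qquad|r-f_w(x_w)+hf_w'(x_w)|_w\ll\delta_w.
$$
By \eqref{e:tay} and $L^2\delta_w\le1$, we get $|f_w(\gamma_w)-r|_w\ll\delta_w$. Thus $\gamma\in A(Q,C_2\delta)$ and $|h|_w\le C_2L\delta_w$ if $C_2$ is large enough.

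\smallskip
{\em The sets $A^*$.} Choose $\sigma=\tau$ with $|\tau_v|_v\asymp\delta_v$ for $v\ne w$ and $|\tau_w|_w\asymp L\delta_w$. Then $\Delta\asymp L\prod\delta_v$ is small. Obtain $G^{(v)}$ by multiplying $\sigma_v$ alone by $\theta_v$.

Let $x\in B'$. There is $z\ne0$ with $H_{G(x)^*}(z)\le c_0\Delta^{n/N}$. Write $F_v=F_{z,v}$. Suppose that $|\theta_v\tau_vF_v'(x_v)|_v\le|G_v(x)^*z|_v$ for some $v\in S$. Then
$$
H_{G^{(v)}(x)^*}(z)\le H_{G(x)^*}(z),\qquad|G^{(v)}(x)^*|=|\theta_v|_v\Delta^n,
$$
which again contradicts \eqref{e:good}. So for all $v\in S$
$$
|\tau_v|_v|z|_v\ll|G_v(x)^*z|_v\ll|\tau_vF_v'(x_v)|_v\ll|\tau_v|_v|z|_v.
$$
It follows that
$$
H(z)\ll\Delta^{-1/N}\ll C_2^{-1/N}Q,\quad|F_v(x_v)|_v\ll|\tau_v|_v|z|_v,\quad|F_v'(x_v)|_v\gg|z|_v.
$$
Put $h=F_w(x_w)/F_w'(x_w)$ and $\gamma=x-he_w$. Then $|h|_w\ll L\delta_w$, and \eqref{e:tay} gives $|F_w(\gamma_w)|_w\ll|h|_w^2|z|_w\ll\delta_w|z|_w$. Thus $\gamma\in A^*(Q,C_2\delta)$ if $C_2$ is large enough. \qed

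\section{\bf Proof of Proposition~\ref{p3}}

This is the usual argument for regular systems \cite{Ber99}, with boxes in place of intervals. Write $P_j=P_w(\rho_j,\delta_j)$ and $P_j'=P_w(\rho_j/a_j,\delta_j)$, so that $P_j\subset P_j'$ and $\mu(P_j)\asymp a_j\mu(P_j')$.

Fix a ball $B\subset B_0$ and let $B'$ be the concentric ball of half the radius. For large $j$ choose a maximal disjoint family of boxes $\gamma+P_j'$, $\gamma\in\Gamma_j$, that meet $B'$. These boxes lie in $B$. By maximality and the hypothesis, the sets $\gamma+P_j'+P_j'+P_j'$ cover half of $B'$. So the family has $\asymp\mu(B)/\mu(P_j')$ members. Let $X_j$ be the union of the corresponding boxes $\gamma+P_j$. Then
$$
\mu(X_j)\asymp a_j\mu(B).
$$

Let $i<j$ and fix one box of $X_i$. If a box $\gamma+P_j$ of $X_j$ meets it, then $\gamma+P_j'$ lies in a fixed translate of $P_i+P_j'+P_j'$. Since $\delta_{v,j}\le\delta_{v,i}$, this translate has measure $\ll\mu(P_i)(1+\rho_j/(a_j\rho_i))$. The boxes $\gamma+P_j'$ are disjoint, and so
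$$
\mu(X_i\cap X_j)\ll\mu(X_i)\,a_j\Big(1+\frac{\rho_j}{a_j\rho_i}\Big)\ll\mu(B)\big(a_ia_j+a_i\kappa^{j-i}\big).
$$
As $\sum a_j=\infty$, the divergence form of the Borel--Cantelli lemma gives
$$
\mu(\limsup X_j)\ge\limsup_{J\to\infty}\frac{\big(\sum_{j\le J}\mu(X_j)\big)^2}{\sum_{i,j\le J}\mu(X_i\cap X_j)}\gg\mu(B).
$$
The implied constant does not depend on $B$. The Lebesgue density theorem, which holds for the doubling measure $\mu$, now gives the proposition. \qed

\section{\bf Proof of Theorem~\ref{t4}}

We count points in boxes adapted to short arcs of the curve, as N.~Elkies does in \cite{Elk}. The error is controlled by passing back and forth between the curve and its dual. Over $\RR$ such an iteration was used by Huxley \cite{Hux} and J.-J.~Huang \cite{Hua}.

We omit the index $v$ from $|\cdot|_v$. Definition~\ref{def} is not needed in this section, and Lemma~\ref{L:shift} uses only that $f$ is of class $C^2$. Since $\phi''(x^0)\ne0$, we can choose $V$ and $B_0$ so that $|\phi'(x)-\phi'(\bar x)|\asymp|x-\bar x|$ on $V$.

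For $\rho\in k_v$ with $0<|\rho|\le1$ put $g_\rho(x)=\rho\,G_{\rho,\rho^2}(x)\in SL_3(k_v)$. Thus
$$
g_\rho(x)y=\big(\rho y_0,\ y_1-xy_0,\ \rho^{-1}(l_2-\phi'(x)l_1)\big),
$$
$$
g_\rho(x)^*z=\big(\rho^{-1}F_z(x),\ z_1+\phi'(x)z_2,\ \rho z_2\big).
$$
Let $H_{\rho,x}$ stand for either $H_{g_\rho(x)}$ or $H_{g_\rho(x)^*}$. Everything below holds for both choices. Put
$$
J(\rho)=\int_{B_0}\Lambda(g_\rho(x))^{-1}\,dx.
$$
The two formulas above show that, for $y\in\PP^2(k)$ and $|\rho|\le|\rho_1|\le1$,
\begin{equation}\label{e:comp}
H_{\rho,x}(y)\gg|\rho|H(y),\qquad H_{\rho_1,x}(y)\le\max\big(|\rho_1|H(y),H_{\rho,x}(y)\big).
\end{equation}
In particular $J(\rho)\ll|\rho|^{-1}$.

\begin{lemma}\label{L:count}
For $R\ge1$, the number of $y\in\PP^2(k)$ such that $H_{\rho,x}(y)\le R$ for some $x\in B_0$ is $\ll|\rho|^{-1}(R^3+R^2J(\rho))$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:shift}, $H_{\rho,\bar x}(y)\asymp H_{\rho,x}(y)$ when $|\bar x-x|\le|\rho|$. So each of these $y$ satisfies $H_{\rho,\bar x}(y)\ll R$ for all $\bar x$ in a subset of $B_0$ of measure $\gg|\rho|$. Now integrate the estimate of Lemma~\ref{L:plane} over $\bar x\in B_0$.
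\end{proof}

\begin{lemma}\label{L:int}
For every $y\in\PP^2(k)$,
$$
\int_{B_0}H_{\rho,x}(y)^{-1}\,dx\ll H(y)^{-1}\log(2/|\rho|).
$$
\end{lemma}

\begin{proof}
Consider $g_\rho$ first. We must show that the integral of $|y|/|g_\rho(x)y|$ is $\ll\log(2/|\rho|)$. Let $c>0$ be a small constant. If $|y_0|<c|y|$, then one of the last two coordinates of $M(x)y$ is $\gg|y|$, and the integrand is bounded. Otherwise
$$
|g_\rho(x)y|\gg|y|\max(|\rho|,|x-y_1/y_0|).
$$
The set where $|x-y_1/y_0|\le t$ has measure $\ll t$, and the estimate follows by summing over dyadic $t$.

For $g_\rho^*$ argue in the same way with $y_2$ in place of $y_0$ and $\phi'(x)+y_1/y_2$ in place of $x-y_1/y_0$. The measure estimate holds because $\phi'$ is bi-Lipschitz.
\end{proof}

\begin{lemma}\label{L:J}
For every $\ve>0$ we have $J(\rho)\ll_\ve|\rho|^{-\ve}$.
\end{lemma}

\begin{proof}
Suppose that $J(\rho)\ll|\rho|^{-\beta}$ for all $\rho$, where $\beta>0$. This is true for $\beta=1$. Let $K\ge1$. The points $x$ with $\Lambda(g_\rho(x))\ge1/K$ contribute $\ll K$ to $J(\rho)$.

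At any other point $\Lambda(g_\rho(x))=H_{\rho,x}(y)<1/K$ for some $y$ and one of the two choices of $H_{\rho,x}$. By \eqref{e:comp}, $H(y)\ll(K|\rho|)^{-1}$. Consider the points $y$ that arise in this way and satisfy $h\le H(y)<2h$, where $h\ge1$ is a power of $2$. Choose $\rho_1$ with $|\rho|\le|\rho_1|\le1$ and $|\rho_1|\asymp1/h$. By \eqref{e:comp}, each of these $y$ satisfies $H_{\rho_1,x}(y)\ll1$ for some $x\in B_0$. By Lemma~\ref{L:count} their number is $\ll h^{1+\beta}$. By Lemma~\ref{L:int} they contribute $\ll h^\beta\log(2/|\rho|)$ to $J(\rho)$. Summing over $h$, we obtain
$$
J(\rho)\ll K+(K|\rho|)^{-\beta}\log(2/|\rho|).
$$
Take $K=|\rho|^{-\beta/(1+\beta)}$. Then the assumed bound holds with any exponent greater than $\beta/(1+\beta)$ in place of $\beta$. So the infimum of the positive exponents for which it holds is $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t4}]
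The left side of \eqref{e:hux} increases with $\delta$, so we may assume that $\delta\ge Q^{-2}$. Choose $\rho$ with $|\rho|\le1$ and $|\rho|\asymp\delta^{1/2}$. If $H(r)\le Q$ and $|f(x)-r|<\delta$, then $y=(1,r)$ satisfies $|g_\rho(x)y|\ll|\rho|$. Hence $H_{g_\rho(x)}(y)\ll\delta^{1/2}Q$. By Lemmas~\ref{L:count} and \ref{L:J}, the number of such $r$ is
$$
\ll\delta Q^3+\delta^{1/2}Q^2J(\rho)\ll_\ve\delta Q^3+\delta^{1/2}Q^{2+\ve/2}\ll\delta Q^3+Q^{1+\ve}.
$$

Now let $s>1/2$ and let \eqref{e:jar} converge. For $Q=2^t$, the points of $B_0$ for which \eqref{e:sim} has a solution with $Q\le H(r)<2Q$ are covered by $\ll\psi(Q)Q^3+Q^{1+\ve}$ discs of diameter $\ll\psi(Q)$. By \eqref{e:cond}, the sum of $Q^3\psi(Q)^{s+1}$ over $t$ converges. In particular $\psi(Q)\ll Q^{-3/(s+1)}$. Since $3s/(s+1)>1$, the sum of $Q^{1+\ve}\psi(Q)^s$ converges too when $\ve$ is small. Therefore $\cH^s(\cS(\psi)\cap B_0)=0$.
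\end{proof}

\end{document}
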